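\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Question}[equation]{Question}

\def\phi{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mcH}{\mathcal H}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Homoclinic points and Anosov diffeomorphisms in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every transitive Anosov diffeomorphism of a closed four-manifold is topologically conjugate to an affine automorphism of a flat manifold. This settles the transitive case of Smale's classification problem in dimension four. In particular, an Anosov symplectomorphism in this dimension has exactly one homoclinic point in each homotopy class. The main step turns the stable and unstable foliations into two symplectic forms which induce opposite orientations.
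\end{abstract}

\maketitle

\section{Introduction}

An orbit is homoclinic if it tends to the same hyperbolic fixed point in the past and in the future. Poincar\'e met such orbits in celestial mechanics, and Smale \cite{smale} explained their effect by finding a uniformly hyperbolic set next to each transverse one. The extreme case is that of an {\em Anosov diffeomorphism}, for which the whole closed manifold $M$ is such a set: there is an invariant splitting $TM=E^u\oplus E^s$ into a uniformly expanded and a uniformly contracted bundle. It is called {\em transitive} if it has a dense orbit. Volume preserving Anosov diffeomorphisms, and hence symplectic ones, are always transitive.

Smale \cite{smale} asked in 1967 for the classification of Anosov diffeomorphisms. The conjectured answer is that all of them are topologically conjugate to affine automorphisms of infranilmanifolds. Franks \cite{franks} and Newhouse \cite{newhouse1} proved this when one of the two bundles is a line bundle, which covers dimensions two and three. Manning \cite{manning} proved it when $M$ is known to be an infranilmanifold. Other results assume a pinched spectrum (Brin $\&$ Manning \cite{brin-manning}), an invariant symplectic form together with smooth invariant foliations (Flaminio $\&$ Katok \cite{flaminio-katok}, Benoist $\&$ Labourie \cite{benoist-labourie}), or an invariant complex structure (Ghys \cite{ghys}). Homological obstructions were found by Hirsch \cite{hirsch}, Ruelle $\&$ Sullivan \cite{ruelle-sullivan} and Gogolev $\&$ Rodriguez Hertz \cite{gogolev-hertz}, and Neofytidis \cite{neofytidis} excluded most four-manifolds with a Thurston geometry. To our knowledge it was open whether a simply connected four-manifold can carry an Anosov diffeomorphism, even a symplectic one.

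Our starting point is the work of Hohloch \cite{hohloch1, hohloch2}. She treats the stable and unstable manifolds of a symplectomorphism of a surface as a pair of Lagrangians and builds Floer homologies from their intersection points. The construction in \cite{hohloch1} uses the {\em contractible} homoclinic points. Above dimension two, a basic question about these points is open already in the uniformly hyperbolic case: can an Anosov symplectomorphism have a contractible homoclinic point other than the fixed point? This is a part of Smale's problem. We answer it in dimension four.

In the following, $M$ is a closed connected four-manifold. Given a hyperbolic fixed point $x$, let $W^u$ and $W^s$ be its unstable and stable manifolds and set $\mcH:=W^u\cap W^s$. The {\em homotopy class} $[p]\in\pi_1(M,x)$ of $p\in\mcH$ is the class of a loop which runs from $x$ to $p$ in $W^u$ and returns in $W^s$. It is well defined since $W^u$ and $W^s$ are injectively immersed Euclidean spaces.

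\begin{Theorem}\label{homoclinic}
Let $x$ be a fixed point of a transitive Anosov diffeomorphism of $M$. Then the map $\mcH\to\pi_1(M,x)$, $p\mapsto[p]$, is a bijection. In particular, $x$ is the only contractible point of $\mcH$.
\end{Theorem}

This is a consequence of our main result.

\begin{Theorem}\label{main}
Every transitive $C^1$ Anosov diffeomorphism of a closed connected four-manifold $M$ is topologically conjugate to a hyperbolic affine automorphism of a closed flat manifold. In particular, a finite cover of $M$ is homeomorphic to the torus $T^4$.
\end{Theorem}

We assume no regularity of the foliations, no pinching and nothing about the topology of $M$. The proof uses symplectic topology even when the diffeomorphism preserves no symplectic form. Instead of regarding the unstable manifolds as Lagrangians, we construct non-invariant forms for which they are symplectic.

\begin{Theorem}\label{twoforms}
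Assume that $M$ carries a smooth transitive Anosov diffeomorphism for which $E^u$ and $E^s$ are orientable of rank two. Then $M$ has two symplectic forms which induce opposite orientations and whose first Chern classes are both torsion. The Euler characteristic and the signature of $M$ vanish.
\end{Theorem}

The forms are obtained by smoothing the currents of Ruelle $\&$ Sullivan and iterating. Their Chern classes are controlled by theorems of Taubes and Liu, which rest on Seiberg--Witten theory. A theorem of Bauer and Li then bounds the Betti numbers of all finite covers of $M$. We turn this bound into divisibility properties of the number of periodic points. These force a finite cover to have the rational cohomology ring of $T^4$, and a last count of periodic points yields the conjugacy.

Several of these ideas have precedents. The passage between foliation cycles and closed forms is due to Sullivan \cite{sullivan1}. Our two forms are an analogue of the two contact structures which Mitsumatsu \cite{mitsumatsu} and Eliashberg $\&$ Thurston \cite{eliashberg-thurston} attach to an Anosov flow in dimension three. Four-manifolds which are complex or symplectic in both orientations were studied by Kotschick \cite{kotschick} and Bande $\&$ Kotschick \cite{bande-kotschick}. Friedl $\&$ Vidussi \cite{friedl-vidussi} applied the Bauer--Li bound to finite covers, and Lefschetz numbers of lifts of Anosov maps were used by Hirsch \cite{hirsch}.

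For Anosov symplectomorphisms in dimension four, Theorem \ref{homoclinic} shows that the Floer complex generated by all homoclinic points is well defined, and it computes its homology (Corollary \ref{floer}). Theorem \ref{main} also removes the Anosov alternative from the known generic dichotomies.

\begin{Corollary}\label{elliptic}
Let $(M,\omega)$ be a closed connected symplectic four-manifold.
\begin{enumerate}
\item If no finite cover of $M$ is homeomorphic to $T^4$, then no symplectomorphism of $M$ is $C^1$-structurally stable among symplectomorphisms.
\item If $\chi(M)\neq0$, then a $C^1$-generic symplectomorphism has a dense set of periodic points all of whose eigenvalues have modulus one.
\end{enumerate}
\end{Corollary}

We do not treat non-transitive Anosov diffeomorphisms, and we determine $M$ only up to homeomorphism.

\section{Currents and symplectic forms}

\subsection{Orientations and coverings}

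In this subsection we make some standard reductions. We refer to \cite{katok-hasselblatt} for structural stability, shadowing and the spectral decomposition.

By structural stability we may assume that the Anosov diffeomorphism $\phi$ is smooth. If $E^u$ or $E^s$ has rank one, then $\phi$ is conjugate to a hyperbolic toral automorphism \cite{franks, newhouse1}. So we assume that both have rank two.

An Anosov diffeomorphism of a connected manifold is transitive if and only if its periodic points are dense, and it is then topologically mixing. Hence iterates of $\phi$ and their lifts to connected finite covers are transitive. Since $\pi_1(M)$ has only finitely many subgroups of a given index, every connected finite cover carries a lift of some iterate of $\phi$ with a fixed point.

\begin{Definition}
A triple $(M,\phi,x)$ is {\em oriented} if $\phi$ is a smooth transitive Anosov diffeomorphism fixing $x$, the bundles $E^u$ and $E^s$ are oriented of rank two, and $\phi$ preserves both orientations.
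\end{Definition}

Passing to a finite cover and an iterate produces an oriented triple. We fix one until the end of Subsection \ref{torus}. We orient $M$ by $E^u\oplus E^s$ and write $\kappa\cdot\kappa'$ for the intersection form on $H^2(M;\R)$. It is invariant under $\phi^*$, and so are the Euler classes $e^u$ and $e^s$ of the two bundles.

Choose a continuous Riemannian metric with $E^u\perp E^s$ and a number $\theta<1$ such that
\[
\|d\phi|_{E^s}\|\leq\theta,\qquad \|d\phi^{-1}|_{E^u}\|\leq\theta .
\]
Let $\xi^u$ and $\xi^s$ be the positive unit bivector fields of $E^u$ and $E^s$. They are continuous.

\subsection{Smoothing the Ruelle--Sullivan currents}

Integration over stable plaques, weighted by the unstable conditional measures of the measure of maximal entropy, defines a current. We use the following properties of it.

\begin{Theorem}[Ruelle $\&$ Sullivan \cite{ruelle-sullivan}]\label{rs}
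Let $\lambda>1$ be the exponential of the topological entropy of $\phi$. There are finite positive measures $\nu^s$ and $\nu^u$ on $M$ with full support such that the currents
\[
T^s(\tau):=\int_M\tau(\xi^s)\,d\nu^s,\qquad T^u(\tau):=\int_M\tau(\xi^u)\,d\nu^u
\]
on $2$-forms $\tau$ are closed and satisfy $\phi_*T^s=\lambda^{-1}T^s$ and $\phi_*T^u=\lambda T^u$.
\end{Theorem}

The supports are full because $\phi$ is transitive.

\begin{Lemma}\label{smoothing}
There are smooth closed $2$-forms $\eta$ and $\zeta$ with $\eta(\xi^u)>0$ and $\zeta(\xi^s)>0$ everywhere, whose classes $\alpha:=[\eta]$ and $\beta:=[\zeta]$ satisfy
\[
\phi^*\alpha=\lambda\alpha,\qquad \phi^*\beta=\lambda^{-1}\beta .
\]
\end{Lemma}

\begin{proof}
Choose smooth vector fields $V_1,\dots,V_l$ which span $TM$ at each point. For $v\in\R^l$ let $g_v$ be the time-one map of $\sum v_iV_i$. If $B\subset\R^l$ is a small ball around $0$, then
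\[
\Psi:B\times M\to M\times M,\qquad (v,y)\mapsto(y,g_v(y))
\]
is a submersion. Fix a smooth positive volume form $\vol$. After shrinking $B$, continuity and compactness give
\begin{equation}\label{transverse}
\vol\bigl(dg_v\,\xi^s(y)\wedge\xi^u(g_v(y))\bigr)>0\qquad\mbox{for all }(v,y)\in B\times M .
\end{equation}
Take $\rho\in C_c^\infty(B)$ with $\rho\geq0$, $\rho(0)>0$ and $\int\rho=1$, and set
\[
T(\tau):=\int_B\rho(v)\,T^s(g_v^*\tau)\,dv .
\]
The current $T$ is closed and homologous to $T^s$.

Integration along the fibres of $\Psi$ yields linear maps $k(y,z):\Lambda^2T_yM\to\Lambda^2T_zM$, smooth in $(y,z)$, such that
\[
\int_B\rho(v)\,\tau(dg_v\,\xi)\,dv=\int_M\tau\bigl(k(y,z)\xi\bigr)\vol(z)
\qquad\mbox{for }\xi\in\Lambda^2T_yM .
\]
Here $k(y,z)\xi$ is the integral of $dg_v\,\xi$ over $\{v\mid g_v(y)=z\}$ against a nonnegative measure. This measure is nonzero when $y$ is close to $z$. The bivector field
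\[
w(z):=\int_Mk(y,z)\xi^s(y)\,d\nu^s(y)
\]
is smooth. Define $\eta(\xi):=\vol(w\wedge\xi)$. Then $T(\tau)=\int_M\tau(w)\vol=\int_M\eta\wedge\tau$, so $\eta$ is closed. By \eqref{transverse} and the full support of $\nu^s$ we have $\eta(\xi^u)>0$. For closed $\tau$,
\[
\int_M\phi^*\eta\wedge\tau=T^s\bigl((\phi^{-1})^*\tau\bigr)=\lambda\,T^s(\tau)=\lambda\int_M\eta\wedge\tau ,
\]
so $\phi^*\alpha=\lambda\alpha$. The form $\zeta$ is obtained from $T^u$ in the same way.
\end{proof}

Since $\phi^*$ preserves the intersection form and $\lambda>1$, we have
\begin{equation}\label{orthogonal}
\alpha\cdot\alpha=\beta\cdot\beta=0,\qquad
\kappa\cdot\alpha=\kappa\cdot\beta=0\quad\mbox{whenever }\phi^*\kappa=\pm\kappa .
\end{equation}

\subsection{Two symplectic forms}

The forms $\eta\pm\zeta$ may be degenerate. This is repaired by iterating one of the summands. We write $M_+$ for $M$ with its given orientation and $M_-$ for $M$ with the opposite one.

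\begin{Proposition}\label{symplectic}
For large $n$, the form
\[
\Omega_\pm:=(\phi^n)^*\eta\pm\zeta
\]
is symplectic and induces the orientation of $M_\pm$. Moreover $\alpha\cdot\beta>0$, and
\[
c_1(\Omega_\pm)=e^u\pm e^s,\qquad c_1(\Omega_\pm)\cdot[\Omega_\pm]=0 .
\]
\end{Proposition}

\begin{proof}
Set $\eta_n:=(\phi^n)^*\eta$ and let $J_n>0$ be the Jacobian of $d\phi^n|_{E^u}$. The two singular values of $d\phi^n|_{E^u}$ are at least $\theta^{-n}$ and their product is $J_n$. Hence
\[
J_n\geq\theta^{-2n},\qquad\|d\phi^n|_{E^u}\|\leq\theta^nJ_n .
\]
All constants below are independent of $n$ and of the point. Choose $c>0$ with $\eta(\xi^u)\geq c$ and $\zeta(\xi^s)\geq c$. For unit vectors $v\in E^u$ and $w\in E^s$ we obtain
\[
\eta_n(\xi^u)\geq cJ_n,\qquad\eta_n(v,w)=O(\theta^{2n}J_n),\qquad\eta_n(\xi^s)=O(\theta^{2n}).
\]
Identify $4$-forms with functions by evaluating them on $\xi^u\wedge\xi^s$. Since $\zeta$ is bounded,
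\[
\eta_n\wedge\zeta\geq c^2J_n-O(\theta^{2n}J_n),\qquad\zeta\wedge\zeta=O(1)=O(\theta^{2n}J_n).
\]
The form $\eta_n\wedge\eta_n$ is the pullback of the fixed form $\eta\wedge\eta$, and the full Jacobian of $\phi^n$ is at most $\theta^{2n}J_n$. Thus $\eta_n\wedge\eta_n=O(\theta^{2n}J_n)$ as well. Altogether
\[
\pm\,\Omega_\pm\wedge\Omega_\pm\geq J_n\bigl(2c^2-O(\theta^{2n})\bigr)>0
\]
for large $n$. Integration gives $2\lambda^n\alpha\cdot\beta>0$.

For large $n$ we also have $\Omega_\pm(\xi^u)>0$. So $E^u$ is a symplectic subbundle with its given orientation. Its symplectic complement projects isomorphically onto $TM/E^u\cong E^s$. This projection preserves the orientation for $\Omega_+$ and reverses it for $\Omega_-$. Therefore $c_1(\Omega_\pm)=e^u\pm e^s$. This class is fixed by $\phi^*$, so by \eqref{orthogonal} it is orthogonal to $[\Omega_\pm]=\lambda^n\alpha\pm\beta$.
\end{proof}

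\section{Chern classes and Betti numbers}

\subsection{Two results from Seiberg--Witten theory}

Gauge theory enters only through the next two theorems. An oriented four-manifold is {\em rational} if it is $S^2\times S^2$ or a blow-up of $\mathbb{CP}^2$. It is {\em irrational ruled} if it is a blow-up of an $S^2$-bundle over a closed oriented surface of positive genus. In both cases the number of blown-up points may be zero. All these manifolds have $b^+=1$.

\begin{Theorem}[Taubes \cite{taubes}, Liu \cite{liu}; see also \cite{mcduff-salamon}]\label{taubesliu}
A closed connected symplectic four-manifold $(X,\Omega)$ with $c_1(\Omega)\cdot[\Omega]>0$ is rational or irrational ruled.
\end{Theorem}

Here $X$ is oriented by $\Omega\wedge\Omega$. Taubes showed that the hypothesis forces $b^+=1$, and Liu treated that case.

\begin{Theorem}[Bauer \cite{bauer}, Li \cite{li}]\label{bauerli}
A closed connected symplectic four-manifold with torsion first Chern class has $b_1\leq4$.
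\end{Theorem}

We also use the identity $c_1^2=2\chi+3\sigma$ for closed almost complex four-manifolds.

\subsection{Vanishing of the Chern classes}

\begin{proof}[Proof of Theorem \ref{twoforms}]
After passing to an iterate we have an oriented triple. Take $\Omega_\pm$ from Proposition \ref{symplectic}, and let $\chi$ and $\sigma$ be the Euler characteristic and the signature of $M_+$.

Fix a sign $\epsilon$ and suppose that $c_1(\Omega_\epsilon)$ is not torsion. By Poincar\'e duality there is a closed $2$-form $\tau$ which pairs positively with $c_1(\Omega_\epsilon)$ on $M_\epsilon$. For small $t>0$ the form $\Omega_\epsilon+t\tau$ is symplectic and has the same Chern class. It satisfies the hypothesis of Theorem \ref{taubesliu}, so $M_\epsilon$ is rational or irrational ruled.

The plane $P$ spanned by $\alpha$ and $\beta$ has signature $(1,1)$. Since $b^+(M_\epsilon)=1$, the intersection form of $M_\epsilon$ is negative definite on $P^\perp$.

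If $M_\epsilon$ were irrational ruled, the products of classes in $H^1(M;\Q)$ would span the line of the fibre class $\kappa$, and $\kappa\cdot\kappa=0$. This rational line is invariant, so $\phi^*\kappa=\pm\kappa$. By \eqref{orthogonal} we would have $\kappa\in P^\perp$, which contradicts definiteness. Hence $M_\epsilon$ is rational, and $\chi>0$. Moreover $c_1(\Omega_\epsilon)\in P^\perp$ gives
\begin{equation}\label{inequality}
2\chi+3\epsilon\sigma\leq0 .
\end{equation}

If $c_1(\Omega_\epsilon)$ is torsion, then \eqref{inequality} holds with equality. So \eqref{inequality} holds for both signs in every case, and $\chi\leq0$. We saw that a non-torsion Chern class implies $\chi>0$. Thus both Chern classes are torsion, and $\chi=\sigma=0$.
\end{proof}

\begin{Definition}
An oriented triple $(M,\phi,x)$ is {\em saturated} if every connected finite covering $M'\to M$ induces an isomorphism on rational cohomology.
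\end{Definition}

\begin{Corollary}\label{saturated}
Every oriented triple becomes saturated after passing to a finite cover and an iterate. Its Betti numbers are then $1,\,b,\,2b-2,\,b,\,1$ with $b\in\{2,3,4\}$.
\end{Corollary}

\begin{proof}
Every connected finite cover of $M$ is symplectic with torsion first Chern class and has $\chi=0$. Its Betti numbers therefore have the stated form, with $b\leq4$ by Theorem \ref{bauerli}. Since $\alpha$ and $\beta$ are independent, $b\geq2$. Choose a cover for which $b$ is maximal. Pullback to any further finite cover is injective on rational cohomology. By maximality the Betti numbers agree, so it is an isomorphism.
\end{proof}

\section{Periodic points and coverings}

In this section $(M,\phi,x)$ is saturated. We set $\pi:=\pi_1(M,x)$, $b:=b_1(M)$ and
\[
L_n:=\#\Fix(\phi^n)\geq1\qquad\mbox{for }n\geq1 .
\]

\subsection{Fixed points of lifts}

At a fixed point of $\phi^n$, the determinant of $1-d\phi^n$ is positive on $E^s$. It is positive on $E^u$ as well, because $E^u$ has even rank and its orientation is preserved. So all fixed points have index $+1$, and $L_n$ is the Lefschetz number of $\phi^n$.

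\begin{Lemma}\label{lifts}
Let $\pi\to G$ be a surjection onto a finite group whose kernel is invariant under $\phi_*$, and let $M_G\to M$ be the associated covering.
\begin{enumerate}
\item Every lift of $\phi^n$ to $M_G$ has exactly $L_n$ fixed points.
\item The order of the subgroup $\{g\in G\mid\phi_*^n(g)=g\}$ divides $L_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The isomorphism $H^*(M;\Q)\to H^*(M_G;\Q)$ intertwines $\phi^n$ with each of its lifts. Hence each lift has Lefschetz number $L_n$. Its fixed points have index $+1$, which proves (1).

The lift $\psi$ fixing the base point satisfies $\psi\circ g=\phi^n_*(g)\circ\psi$ for $g\in G$. So the subgroup in (2) commutes with $\psi$ and acts freely on $\Fix(\psi)$.
\end{proof}

\subsection{Nilpotent quotients}

We now apply Lemma \ref{lifts} to finite $p$-groups. Let $\Gamma_j\subset\pi$ consist of the elements which have a positive power in the $j$th term of the lower central series, so that $\Gamma_1=\pi$. These subgroups are characteristic. The quotient $\Gamma_j/\Gamma_{j+1}$ is free abelian of finite rank $d_j$, and $d_1=b$.

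\begin{Proposition}\label{nilpotent}
For $j\leq3$, no eigenvalue of $\phi_*$ on $\Gamma_j/\Gamma_{j+1}$ is a root of unity. Moreover
\[
d:=d_1+d_2+d_3\leq2b .
\]
\end{Proposition}

\begin{proof}
{\em The finite quotients.} The group $N:=\pi/\Gamma_4$ is finitely generated, torsion-free and nilpotent of class at most three. By Malcev's theory (see \cite[Chapter 6]{segal}) it embeds in a rational Lie algebra $\mathfrak n$ of dimension $d$, equipped with the Baker--Campbell--Hausdorff product $*$. The automorphism $\phi_*$ extends to a linear automorphism $\Phi$ of $\mathfrak n$. The eigenvalues of $\Phi$ are those of $\phi_*$ on the three quotients $\Gamma_j/\Gamma_{j+1}$.

Choose $X_1,\dots,X_d\in N$ which represent bases of these quotients, in increasing order of $j$. They form a basis of $\mathfrak n$. The elements of $N$ are the products $(t_1X_1)*\dots*(t_dX_d)$ with $t\in\Z^d$. The $X_i$-coordinate of such a product is $t_i$ plus a rational polynomial in $t_1,\dots,t_{i-1}$.

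Fix a prime $p>3$ which divides no denominator occurring in these polynomials, in the structure constants of $\mathfrak n$, or in the matrices of $\Phi^{\pm1}$. Reducing coordinates modulo $p^k$ gives a group
\[
G_k:=\bigl((\Z/p^k\Z)^d,*\bigr)
\]
and a homomorphism $\pi\to G_k$. It is surjective by the triangular form of the coordinates. Its kernel is invariant, and $\phi_*$ acts on $G_k$ by the matrix $\Phi$.

{\em Roots of unity.} Suppose that $\Phi^n$ has the eigenvalue $1$. Then it fixes a primitive integer vector, whose multiples form a subgroup of order $p^k$ in $G_k$. By Lemma \ref{lifts}, $p^k$ divides $L_n$ for all $k$. This contradicts $L_n\geq1$.

{\em The bound on $d$.} Choose $m\geq1$ such that $\Phi^m$, and also the action of $\phi^m$ on $H^*(M;\Z)/\mathrm{torsion}$, are congruent to the identity modulo $p$. Then $\Phi^{mp^k}$ acts trivially on $G_k$. By Lemma \ref{lifts}, the $p$-adic valuation satisfies
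\begin{equation}\label{valuation}
v_p(L_{mp^k})\geq kd\qquad\mbox{for all }k .
\end{equation}

By Corollary \ref{saturated}, the even and the odd cohomology of $M$ both have rank $2b$. Using the $p$-adic logarithm, write the actions of $\phi^m$ on them as $\exp(B_0)$ and $\exp(B_1)$. Here $B_0$ and $B_1$ are $2b\times2b$ matrices with entries in $p\Z_p$. For all integers $s\geq1$ the Lefschetz formula reads
\[
L_{ms}=\sum_{j\geq1}c_js^j,\qquad c_j:=\frac{\tr B_0^j-\tr B_1^j}{j!}\in\Z_p .
\]
If $c_1=\dots=c_{2b}=0$, then $B_0$ and $B_1$ have the same characteristic polynomial by Newton's identities. Then all $c_j$ vanish, which contradicts $L_m\geq1$. So the least index $j_0$ with $c_{j_0}\neq0$ is at most $2b$. For $k>v_p(c_{j_0})$ we get
\[
v_p(L_{mp^k})=kj_0+v_p(c_{j_0}).
\]
Comparing with \eqref{valuation} and letting $k\to\infty$ yields $d\leq j_0\leq2b$.
\end{proof}

\subsection{The cohomology ring}

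If many cup products vanish, then the nilpotent quotients of $\pi$ are large. Let $r$ be the rank of the cup product $\Lambda^2H^1(M;\Q)\to H^2(M;\Q)$.

\begin{Lemma}\label{ranks}
We have $d_2=\binom b2-r$ and $d_3\geq r+b\,d_2-\binom b3-(2b-2)$.
\end{Lemma}

\begin{proof}
We use Sullivan's $1$-minimal model \cite{sullivan2, griffiths-morgan}. It is the exterior algebra on spaces $V_1,V_2,\dots$ placed in degree one, with a differential $D$. One has $V_1=H^1(M;\Q)$ and $DV_1=0$, and $D$ identifies $V_{j+1}$ with the kernel of
\[
H^2\bigl(\Lambda(V_1\oplus\dots\oplus V_j)\bigr)\to H^2(M;\Q).
\]
Sullivan's theorem gives $\dim V_j=d_j$.

The case $j=1$ is the formula for $d_2$. The space $H^2(\Lambda(V_1\oplus V_2))$ contains the direct sum of $\Lambda^2V_1/DV_2$ and the kernel of $D:V_1\otimes V_2\to\Lambda^3V_1$. The first summand has dimension $r$, and the second has dimension at least $b\,d_2-\binom b3$. Subtracting $b_2(M)=2b-2$ gives the bound on $d_3$.
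\end{proof}

\begin{Proposition}\label{ring}
We have $b=4$, and the cup product induces an isomorphism $\Lambda^*H^1(M;\Q)\to H^*(M;\Q)$.
\end{Proposition}

\begin{proof}
We go through the cases of Corollary \ref{saturated}.

{\em Case $b=2$.} The space $H^2(M;\R)$ is spanned by $\alpha$ and $\beta$, so its eigenvalues are $\lambda^{\pm1}$. On the rational line $\Lambda^2H^1$ the eigenvalue is $\pm1$. Hence $r=0$ and $d_2=1$. But then $\phi_*$ acts by $\pm1$ on $\Gamma_2/\Gamma_3\cong\Z$, which contradicts Proposition \ref{nilpotent}.

{\em Case $b=3$.} Since $\Lambda^4H^1=0$, the image of $\Lambda^2H^1$ is isotropic in the four-dimensional space $H^2$. So $r\leq2$, and the cup product has a nonzero kernel. The eigenvalues of $\phi^*$ on $\Lambda^2H^1$ are, up to sign, the inverses of those on $H^1$. By Proposition \ref{nilpotent} none of them is $\pm1$. The characteristic polynomial on $\Lambda^2H^1$ is a monic integer cubic with constant term $\pm1$, and is therefore irreducible over $\Q$. The kernel of the cup product is an invariant rational subspace, so $r=0$. Lemma \ref{ranks} gives $d\geq3+3+4>6$, which contradicts Proposition \ref{nilpotent}.

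{\em Case $b=4$.} Suppose that the cup product $\Lambda^4H^1\to H^4$ vanishes. Then the image of $\Lambda^2H^1$ is isotropic in the six-dimensional space $H^2$, so $r\leq3$. Lemma \ref{ranks} gives
\[
d\geq4+(6-r)+(14-3r)\geq12>8,
\]
which again contradicts Proposition \ref{nilpotent}.

Thus $b=4$ and the ring homomorphism $\Lambda^*H^1\to H^*$ is nonzero in degree four. Every nonzero ideal of an exterior algebra contains the top degree, so this homomorphism is injective. Both sides have dimension $16$.
\end{proof}

\section{Conjugacy}

\subsection{The saturated case}\label{torus}

Let $(M,\phi,x)$ still be saturated. Set $H:=H_1(M;\Z)/\mathrm{torsion}\cong\Z^4$ and let $A$ be the automorphism of $H$ induced by $\phi$. It acts on $H_\R:=H\otimes\R$ and on the torus $H_\R/H$. By Proposition \ref{ring} we have $\det A=1$ and
\begin{equation}\label{count}
L_n=\det(1-A^n).
\end{equation}

\begin{Lemma}
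$A$ is hyperbolic.
\end{Lemma}

\begin{proof}
Suppose that $\mu$ is an eigenvalue of modulus one. It is not a root of unity by Proposition \ref{nilpotent}. So it is not real, and $\mu^{-1}=\bar\mu$ is a second eigenvalue. The remaining two have the form $\nu^{\pm1}$. By Kronecker's theorem they do not lie on the unit circle, so they are real. The eigenvalues of $\phi^*$ on $H^2=\Lambda^2H^1$ are then $1$, $1$ and the non-real numbers $\mu^{\pm1}\nu^{\pm1}$. But $\lambda>1$ is a real eigenvalue.
\end{proof}

\begin{Proposition}\label{conjugacy}
$\phi$ is topologically conjugate to the automorphism $A$ of $H_\R/H$.
\end{Proposition}

\begin{proof}
{\em The semiconjugacy.} This step is due to Franks \cite{franks}. Let $\hat M\to M$ be the covering with deck group $H$, whose action we write additively. Let $\hat\phi$ be the lift fixing the base point, so that $\hat\phi(y+v)=\hat\phi(y)+Av$. Integration of closed $1$-forms gives an $H$-equivariant map $h_0:\hat M\to H_\R$. The difference $\delta:=h_0\circ\hat\phi-Ah_0$ descends to $M$. Let $\delta^u$ and $\delta^s$ be its components in the unstable and stable spaces of $A$. The series
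\[
w:=\sum_{j\geq0}A^{-j-1}\,\delta^u\circ\phi^j-\sum_{j\geq1}A^{j-1}\,\delta^s\circ\phi^{-j}
\]
converges uniformly and solves $Aw-w\circ\phi=\delta$. So $\hat h:=h_0+w$ satisfies $\hat h\circ\hat\phi=A\hat h$. It descends to a continuous map $h:M\to H_\R/H$ with $h\circ\phi=A\circ h$.

{\em Injectivity on periodic points.} Fix $n\geq1$ and consider the finite group $G:=H/(A^n-1)H$. The fixed points of $A^n$ on the torus are the points $(A^n-1)^{-1}v$ with $v\in H$, and they correspond bijectively to the classes of $v$ in $G$.

Given $v\in H$, the map $y\mapsto\hat\phi^n(y)-v$ induces a lift of $\phi^n$ to $M_G$. This lift has a fixed point by Lemma \ref{lifts}. So there are $y\in\hat M$ and $v'\in v+(A^n-1)H$ with $\hat\phi^n(y)=y+v'$. The image of $y$ in $M$ is fixed by $\phi^n$, and $\hat h(y)=(A^n-1)^{-1}v'$. Hence $h$ maps $\Fix(\phi^n)$ onto $\Fix(A^n)$. By \eqref{count} these two sets have the same cardinality. Since any two periodic points have a common period, $h$ is injective on the set of all periodic points.

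{\em Injectivity.} The set $Z:=\{(y,z)\in M\times M\mid h(y)=h(z)\}$ is compact and invariant under the Anosov diffeomorphism $F:=\phi\times\phi$. It contains the diagonal $\Delta$.

Let $(y,z)$ be chain recurrent for $F|_Z$, and let $\varepsilon>0$ be small. A sufficiently fine periodic pseudo-orbit in $Z$ through $(y,z)$ is $\varepsilon$-shadowed by the orbit of a periodic point $(y',z')$ of $F$. By uniform continuity of $h$, the full $A$-orbits of $h(y')$ and $h(z')$ stay closer than an expansivity constant of $A$. So $h(y')=h(z')$, and therefore $y'=z'$. As $\varepsilon$ is arbitrary, $(y,z)\in\Delta$.

Now let $(y,z)\in Z$ be arbitrary. Its forward and backward limit sets consist of chain recurrent points of $F|_Z$, so they lie in $\Delta$. Since $F|_\Delta$ is transitive, there are arbitrarily fine pseudo-orbits in $\Delta$ from the forward limit set to the backward one. Hence $(y,z)$ is itself chain recurrent for $F|_Z$, and lies in $\Delta$.

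Thus $h$ is injective. By invariance of domain it is a homeomorphism onto the torus.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

It remains to undo the passage to a cover and an iterate.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi_0:M_0\to M_0$ be the given diffeomorphism. As explained in Section 2, we may assume that it is smooth and that both bundles have rank two. Let $\Pi$ be the deck group of the universal cover of $M_0$. By Corollary \ref{saturated} and Proposition \ref{conjugacy}, this cover can be identified homeomorphically with $\R^4$ in such a way that
\begin{enumerate}
\item a subgroup of finite index in $\Pi$ acts as a lattice of translations,
\item some lift of a positive iterate of $\phi_0$ is a hyperbolic linear map $A$.
\end{enumerate}

Let $\mathcal G$ be the group of all lifts of all powers of $\phi_0$, so that $\mathcal G/\Pi\cong\Z$. The lattice contains a subgroup $\Lambda$ of finite index which is characteristic in $\Pi$, hence normal in $\mathcal G$. The group $\mathcal G/\Lambda$ is a semidirect product of a finite normal subgroup with $\Z$. So it has a central infinite cyclic subgroup of finite index. After replacing $A$ by a power, we may assume that its class lies in this subgroup.

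Let $g\in\mathcal G$. Since $g$ normalizes $\Lambda$, we can write $g=B+w$ with $B$ linear and $w$ periodic under $\Lambda$, hence bounded. Since $A$ is central modulo $\Lambda$, there is $v\in\Lambda$ with $g(Ay)=Ag(y)+v$ for all $y$. Separating the linear and the bounded parts gives
\[
BA=AB,\qquad w(Ay)=Aw(y)+v .
\]
The image of $w-(1-A)^{-1}v$ is therefore a bounded set invariant under $A^{\pm1}$. By hyperbolicity it is $\{0\}$. So $w$ is constant and $g$ is affine.

In particular $\Pi$ acts freely and cocompactly by affine maps. Their linear parts form a finite group and thus preserve a Euclidean metric. So $\R^4/\Pi$ is a closed flat manifold, and $\phi_0$ is conjugate to an affine automorphism of it. Some positive power of a lift of $\phi_0$ agrees with a positive power of $A$ modulo $\Lambda$, so the linear part is hyperbolic.
\end{proof}

\section{Examples}

\subsection{Flat manifolds}

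For a hyperbolic automorphism of $T^4$ with two-dimensional unstable space, one may take $\eta=du_1\wedge du_2$ and $\zeta=ds_1\wedge ds_2$ in linear unstable and stable coordinates. The forms $\eta\pm\zeta$ are already symplectic.

The torus is not the only manifold occurring in Theorem \ref{main}. Examples of the following kind go back to Shub \cite{shub}. Let $C=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ and let $e\in T^2$ have order two. Then $C\times C$ commutes with the free symplectic involution $(y,z)\mapsto(y+e,-z)$ of $T^2\times T^2$. It induces an Anosov symplectomorphism of the quotient, which is flat and has $b_1=2$.

\subsection{Kummer surfaces}

Regard $T^2$ as an elliptic curve and let $C$ act on $T^2\times T^2$ by $(y,z)\mapsto(5y+2z,\,2y+z)$. This induces an automorphism of the K3 surface which resolves $(T^2\times T^2)/\pm1$. It preserves the real part of the holomorphic $2$-form, which is symplectic. Outside the sixteen exceptional spheres it is uniformly hyperbolic for the flat metric. The periodic points in this region have infinitely many homoclinic points, and all of them are contractible. So Theorem \ref{homoclinic} fails if hyperbolicity is assumed only on an open dense invariant set.

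\section{Homoclinic points and symplectic dynamics}

\subsection{Homotopy classes and the Floer complex}

\begin{proof}[Proof of Theorem \ref{homoclinic}]
Lift $x$ to a point $\tilde x$ of the universal cover. Each $p\in\mcH$ has a unique lift $\tilde p$ on the unstable manifold of $\tilde x$. We have $[p]=g$ if and only if $\tilde p$ lies on the stable manifold of $g\tilde x$. The lift of the conjugacy in Theorem \ref{main} and its inverse are uniformly continuous. So it maps these two manifolds onto affine subspaces of $\R^4$ with complementary directions, and these meet in exactly one point.
\end{proof}

Let $\phi$ now preserve a symplectic form $\omega$, so that $W^u$ and $W^s$ are Lagrangian planes. Fix an $\omega$-compatible almost complex structure. By a {\em connecting strip} we mean a holomorphic map $\R\times[0,1]\to M$ with boundary lines in $W^u$ and $W^s$ which converges at both ends to points of $\mcH$. Continuity and convergence of the boundary lines refer to the manifold topologies of $W^u$ and $W^s$, as in \cite{hohloch1}.

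\begin{Corollary}\label{floer}
Let $x$ be a fixed point of an Anosov symplectomorphism of a closed connected four-manifold. Then all connecting strips are constant. The Floer complex generated by all of $\mcH$ thus has zero boundary operator, and its homology is the free abelian group on $\pi_1(M,x)$.
\end{Corollary}

\begin{proof}
A strip from $p$ to $q$ shows that $[p]=[q]$, so $p=q$ by Theorem \ref{homoclinic}. Its boundary lines close up to loops in $W^u$ and $W^s$. Filling them with disks in these Lagrangian planes gives a sphere with the same symplectic area as the strip. Since $\pi_2(M)=0$ by Theorem \ref{main}, this area is zero and the strip is constant.
\end{proof}

\subsection{Stability and elliptic points}

\begin{proof}[Proof of Corollary \ref{elliptic}]
Newhouse \cite{newhouse2} proved that a $C^1$-structurally stable symplectomorphism of a closed manifold is Anosov. It is then transitive, and (1) follows from Theorem \ref{main}.

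By Catalan $\&$ Horita \cite{catalan-horita}, a $C^1$-generic symplectomorphism of a closed four-manifold is Anosov, or is partially hyperbolic with two-dimensional centre, or has a dense set of totally elliptic periodic points. In the first case $\chi(M)=0$ by Theorem \ref{main}. In the second case the unstable bundle is a line field, so again $\chi(M)=0$. This proves (2).
\end{proof}

Transitivity entered the proof of Theorem \ref{main} through the full support of the currents and through the last step of Proposition \ref{conjugacy}. We close with the problems which our method leaves open.

\begin{Question}
\begin{enumerate}
\item Is every Anosov diffeomorphism of a closed four-manifold transitive?
\item Is the manifold in Theorem \ref{main} diffeomorphic to a flat manifold?
\item Can an Anosov symplectomorphism in dimension six or more have a contractible homoclinic point other than the fixed point?
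\end{enumerate}
\end{Question}

\end{document}
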